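\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem}
\setlist[enumerate,1]{label=(\alph*)}
\newtheorem{thm}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{notation}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title{Smooth contractible hypersurfaces of log general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A smooth affine variety is an \emph{exotic $\C^m$} if it is diffeomorphic, but not isomorphic, to $\C^m$. In 1994 Zaidenberg asked whether a smooth contractible hypersurface in $\C^n$ can be of log general type. His related \emph{Isotriviality Conjecture} predicts that a polynomial with a contractible zero fiber has pairwise isomorphic general fibers.

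We show that for every $n\geq 5$ there are uncountably many pairwise non-isomorphic smooth contractible hypersurfaces of log general type in $\C^n$. For $n=5$ they are fibers of one explicit polynomial. We also prove that the Isotriviality Conjecture, which is true for $n=2$, fails for every $n\geq 3$.
\end{abstract}

\maketitle

\section{Introduction}

All varieties in this paper are defined over $\C$, and topological terms refer to the Euclidean topology. A smooth variety $X$ is \emph{of log general type} if its logarithmic Kodaira dimension $\kappa(X)$ equals $\dim X$. The first smooth contractible affine variety other than an affine space was found by Ramanujam \cite{Ra}, and it is a surface of log general type. In dimension $m\geq 3$, every smooth contractible affine variety is diffeomorphic to $\R^{2m}$, see \cite{CD}. Those not isomorphic to $\C^m$ are called \emph{exotic}.

Many exotic affine spaces are given by a single equation, and many are of log general type, see Section \ref{sec:literature}. To our knowledge, none was known to have both properties. This led to the following question, posed for $n>3$ in \cite[2.1]{Za1} and for arbitrary $n$ in \cite{Za3}.

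\begin{question}[Zaidenberg]\label{q:main}
Is there a smooth contractible hypersurface of log general type in $\C^n$?
\end{question}

The same two problem lists contain a prediction about the other fibers of the defining polynomial. For $n=2$ it follows from the Lin--Zaidenberg theorem \cite{LZ}.

\begin{conjecture}[{Zaidenberg Isotriviality Conjecture \cite{Za3}, cf.\ \cite[2.2]{Za1}}]\label{conj:iso}
Let $p\in \C[x_1,\dots,x_n]$ be irreducible. If the hypersurface $\{p=0\}$ is contractible, then the general fibers of $p$ are pairwise isomorphic.
\end{conjecture}

Our main result is a positive answer to Question \ref{q:main}.

\begin{thm}\label{thm:main}
For every $n\geq 5$, the space $\C^n$ contains uncountably many pairwise non-isomorphic smooth contractible hypersurfaces of log general type.
\end{thm}

Each of these hypersurfaces is an exotic $\C^{n-1}$. They are obtained by induction on $n$, starting from the following ones.

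\begin{thm}[Explicit fourfolds]\label{thm:five}
Define $p\in \C[x,y,z,u,v]$ by
\[
p=AB(A+B)-z,\qquad A=x(1+zu)^2-y^3z^2v^2,\qquad B=y(1+zu)-x^2z^3v^3 .
\]
For every $c\in\C^*$, the fiber $X_c=\{p=c\}\subseteq \C^5$ is smooth, contractible and of log general type. It is isomorphic to $X_{c'}$ for only finitely many $c'\in\C^*$.
\end{thm}

In particular, $p-1$ is a counterexample to Conjecture \ref{conj:iso} in which the general fibers are themselves contractible. Without this extra property, three variables suffice.

\begin{thm}[Failure of isotriviality]\label{thm:iso}
Let $n\geq 3$, and consider
\[
q=\frac{(1+z+z^2x)^3-(1+z^2y)^7-3z}{z^2}\in\C[x,y,z]
\]
as a polynomial on $\C^n$. Then $q$ has no critical points, its zero fiber is contractible, and no two of its fibers are isomorphic. Hence Conjecture \ref{conj:iso} fails for every $n\geq 3$.
\end{thm}

We now explain where the polynomial $p$ comes from. We do not embed a homology plane of log general type into $\C^3$. Instead, we realize such a surface $S$ as the general fiber of a morphism $\pi\colon \C^4\to\C^2$, which is a trivial bundle away from the coordinate axes and has a linear section. We choose a cubic $\Gamma\subseteq\C^2$ disjoint from the axes and put $H=\pi^{-1}(\Gamma)\cong \Gamma\times S$.

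The divisor $H$ has two properties. First, $\C^4\setminus H$ is of log general type, because both $S$ and $\C^2\setminus\Gamma$ are. Second, all the homology of $H$ is carried by the curve in which $H$ meets the linear section. We blow up this curve and remove the proper transform of $H$. The first property makes the result a variety of log general type, and the second one makes it contractible. It is a hypersurface because the center is cut out on $H$ by linear equations.

\begin{rem}
The method needs five variables. We do not decide whether hypersurfaces as in Question \ref{q:main} exist in $\C^3$ or in $\C^4$.
\end{rem}

Here is the plan of the paper. Section \ref{sec:prelim} collects standard facts, and Section \ref{sec:modifications} treats the modifications we use. Section \ref{sec:literature} relates our construction to earlier ones. The two properties of $H$ are proved in Sections \ref{sec:family} and \ref{sec:kappa}. Theorems \ref{thm:main} and \ref{thm:five} are deduced in Section \ref{sec:proof}, and Theorem \ref{thm:iso} is proved in Section \ref{sec:iso}.

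\section{Preliminaries}\label{sec:prelim}

\subsection{Logarithmic forms}\label{sec:forms}

Let $V$ be a smooth connected variety, and let $\bar V$ be a smooth projective completion whose boundary $D$ is a simple normal crossing divisor. For $m\geq 1$ we put
\[
\cL_m(V)=H^0(\bar V,m(K_{\bar V}+D)),
\]
and we view this as a space of $m$-canonical forms on $V$. The variety $V$ is of log general type if and only if, for some $m$, the ratios of elements of $\cL_m(V)$ generate a field of transcendence degree $\dim V$.

Call a rational $m$-canonical form \emph{logarithmic} if it has a pole of order at most $m$ along every prime divisor on every smooth projective model of $V$. This is a birational notion. Since the pair $(\bar V,D)$ is log canonical, we have
\begin{equation}\label{eq:log}
\cL_m(V)=\{\text{logarithmic $m$-canonical forms which are regular on }V\}.
\end{equation}
In particular, $\cL_m(V)$ does not depend on the completion, and a dense open subset of a variety of log general type is again of log general type. Taking the product of completions, we get an inclusion
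\begin{equation}\label{eq:product}
\cL_m(V)\otimes \cL_m(V')\subseteq \cL_m(V\times V').
\end{equation}
We write $\C^{**}=\C\setminus\{0,1\}$. This is a curve of log general type.

We will use two classical results.

\begin{lem}\label{lem:classical}
Let $V$ and $V'$ be smooth connected varieties.
\begin{enumerate}
\item\label{item:aut} \cite[Theorem 11.12]{Ii} If $V$ is of log general type, then $\Aut(V)$ is finite.
\item\label{item:cancel} \cite{IF} If $\kappa(V)\geq 0$ and $V\times \C^r\cong V'\times \C^r$, then $V\cong V'$.
\end{enumerate}
\end{lem}

\subsection{Removing a smooth divisor}\label{sec:gysin}

Homology is always taken with integer coefficients. Let $E$ be a smooth divisor on a smooth connected variety $V$. The Thom isomorphism $H_k(V,V\setminus E)\cong H_{k-2}(E)$ gives the Gysin sequence
\begin{equation}\label{eq:gysin}
\dots\to H_{k-1}(E)\to H_k(V\setminus E)\to H_k(V)\to H_{k-2}(E)\to\cdots
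\end{equation}
Its first map sends a cycle in $E$ to the tube over it, that is, to its preimage in the boundary of a tubular neighborhood. The tube over a point is called a \emph{meridian}. The map $\pi_1(V\setminus E)\to\pi_1(V)$ is surjective, and its kernel is normally generated by meridians, one for each component of $E$.

\section{Modifications with a small center}\label{sec:modifications}

The morphisms considered below are special cases of the affine modifications of Kaliman \cite{Ka2} and Kaliman--Zaidenberg \cite{KZ}.

\begin{dfn}[Admissible modification]\label{def:adm}
Let $Y$ be a smooth connected affine variety, and let $g$ be a regular function on $Y$ whose zero scheme $H$ is a nonempty smooth divisor. Let $X$ be a smooth connected affine variety. A morphism $\sigma\colon X\to Y$ is an \emph{admissible modification along $H$} if the following conditions hold.
\begin{enumerate}
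\item The zero scheme $E$ of $\sigma^*g$ is a smooth divisor, and $\sigma$ restricts to an isomorphism $X\setminus E\to Y\setminus H$.
\item The map $\sigma|_E\colon E\to H$ induces an isomorphism in homology.
\item The closure of $\sigma(E)$, called the \emph{center}, has codimension at least $3$ in $Y$.
\end{enumerate}
We identify $X\setminus E$ with $W=Y\setminus H$.
\end{dfn}

Part \ref{item:top} of the next lemma is known, see \cite[Theorem 3.5]{Ka2} and \cite[\S 3]{KZ}. We include its short proof.

\begin{lem}\label{lem:modification}
Let $\sigma\colon X\to Y$ be an admissible modification along $H$.
\begin{enumerate}
\item\label{item:top} If $Y$ is contractible, then so is $X$.
\item\label{item:forms} For every $m\geq 1$ we have $\cL_m(X)=\cL_m(W)$, and all these forms vanish along $E$. In particular, $\kappa(X)=\kappa(W)$.
\end{enumerate}
\end{lem}

\begin{proof}
\ref{item:top} The Thom classes of $H$ and $E$ are the pullbacks of the generator of $H^2(\C,\C^*)$ by $g$ and by $\sigma^*g$. Hence the Thom isomorphisms identify the map $H_k(X,W)\to H_k(Y,W)$ with $(\sigma|_E)_*\colon H_{k-2}(E)\to H_{k-2}(H)$, which is bijective. By the five lemma, $\sigma$ induces an isomorphism in homology.

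The components of $E$ correspond bijectively to those of $H$. On a small disc transversal to $E$ the function $\sigma^*g$ has a simple zero, so the image of this disc is transversal to $H$. Thus meridians of $E$ are meridians of $H$, and $\pi_1(X)$, $\pi_1(Y)$ are the same quotient of $\pi_1(W)$. So $X$ is acyclic and simply connected. It is contractible by the theorems of Hurewicz and Whitehead.

\ref{item:forms} Put $d=\dim Y$. At each point of $E$, the differential of $\sigma|_E$ has rank at most $d-3$, so that of $\sigma$ has rank at most $d-2$. Therefore the Jacobian of $\sigma$ vanishes to order at least $2$ along $E$.

A form $\omega\in\cL_m(W)$ has a pole of order at most $m$ along $H$. Since $\sigma^*g$ has a simple zero along $E$, the form $\sigma^*\omega$ vanishes along $E$ to order at least $2m-m>0$. By \eqref{eq:log}, it lies in $\cL_m(X)$. The opposite inclusion follows from \eqref{eq:log}, too.
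\end{proof}

Moving the center is a standard source of moduli, cf.\ \cite[\S 4]{Ka2}. In our setting it works as follows.

\begin{lem}\label{lem:moduli}
Fix $Y$ and $H$ as in Definition \ref{def:adm}, and assume that $W=Y\setminus H$ is of log general type. Let $\sigma_i\colon X_i\to Y$, $i\in I$, be admissible modifications along $H$. Assume that each center occurs for only finitely many $i$. Then each $X_i$ is isomorphic to $X_j$ for only finitely many $j\in I$.
\end{lem}

\begin{proof}
Choose $m$ with $\cL_m(W)\neq 0$, and let $W'\subseteq W$ be the complement of the common zero locus of $\cL_m(W)$. Since $W'$ is of log general type, the group $\Aut(W')$ is finite by Lemma \ref{lem:classical}\ref{item:aut}. By Lemma \ref{lem:modification}\ref{item:forms}, $W'$ is also the complement in $X_j$ of the common zero locus of $\cL_m(X_j)$, for every $j$.

Fix $i$, and let $\psi\colon X_i\to X_j$ be an isomorphism. It restricts to an automorphism of $W'$, and this automorphism determines the morphism $\sigma_j\circ\psi\colon X_i\to Y$. Let $E_j=\sigma_j^{-1}(H)$. The divisor $\psi^{-1}(E_j)$ is a union of irreducible components of $X_i\setminus W'$. So there are finitely many possibilities for the pair $(\sigma_j\circ \psi,\,\psi^{-1}(E_j))$. This pair determines the center of $\sigma_j$, hence there are finitely many possibilities for $j$.
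\end{proof}

\section{Relation to earlier constructions}\label{sec:literature}

We follow the survey \cite{Za2}. Tom Dieck and Petrie \cite{tDP1} found contractible surfaces in $\C^3$ with $\kappa=1$. Kaliman and Makar-Limanov \cite{KML} showed that every smooth contractible surface with $\kappa=1$ embeds in $\C^3$, see \cite[1.7]{Za2}. The polynomial $q$ from Theorem \ref{thm:iso} is, up to rescaling, one of theirs, so the contractibility of its zero fiber is known. What is new in Theorem \ref{thm:iso} is the statement about the other fibers.

In higher dimensions, contractible hypersurfaces were constructed by Dimca (see \cite{CD}), Kaliman \cite{Ka1}, tom Dieck \cite{tD}, and Koras and Russell \cite{KR}. Kaliman's examples include threefolds in $\C^4$ with $\kappa=2$. These constructions rest on $\C^*$-actions, which a variety of log general type cannot have by Lemma \ref{lem:classical}\ref{item:aut}. On the other hand, products of contractible surfaces of log general type are exotic affine spaces of log general type \cite[1.5]{Za2}, but they come with no embedding of codimension one.

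Our surface $S$ is one of the $\C^{**}$-fibered homology planes described by Miyanishi and Sugie \cite{MS}. It arises from three horizontal and three vertical lines on $\P^1\times\P^1$ by expansions at four nodes. The exponents in Notation \ref{not:main} are chosen to satisfy the determinant criterion for the acyclicity of such surfaces, see \cite{tDP2} and \cite[Lemma 3.3]{Pe}. We give a direct proof in Proposition \ref{prop:S}. The inductive step in the proof of Theorem \ref{thm:main} is the hyperbolic modification of tom Dieck \cite{tD}, performed over two points instead of one.

\section{A family of homology planes in $\C^4$}\label{sec:family}

\begin{notation}\label{not:main}
Let $x_1,\dots,x_4$ be coordinates on $\C^4$, and let $T=(\C^*)^4\subseteq\C^4$. Put
\[
M_1=x_1x_2^2,\qquad M_2=x_3^2x_4^3,\qquad M_3=x_2x_4,\qquad M_4=x_1^2x_3^3,
\]
\[
F=M_1-M_2,\qquad G=M_3-M_4,\qquad \pi=(F,G)\colon \C^4\to\C^2 .
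\]
Let $s,t$ be coordinates on $\C^2$, and put
\[
h=st(s+t),\qquad \Gamma=\{h=1\},\qquad g=h(F,G)-1 .
\]
Finally, let $S=\pi^{-1}(1,1)$ and $H=\pi^{-1}(\Gamma)=\{g=0\}$, both with their natural scheme structures.
\end{notation}

The matrix of exponents of $M_1,\dots,M_4$ has determinant
\begin{equation}\label{eq:det}
\det\begin{pmatrix}1&2&0&0\\0&0&2&3\\0&1&0&1\\2&0&3&0\end{pmatrix}=1 .
\end{equation}
Therefore $(M_1,\dots,M_4)$ is an automorphism of the torus $T$.

\begin{prop}\label{prop:S}
The surface $S$ is smooth and connected, and $H_k(S)=0$ for $k>0$.
\end{prop}

\begin{proof}
Put $S^\circ=S\cap T$. In the coordinates $M_i$ on $T$, it is the set of points $(\xi,\xi-1,\eta,\eta-1)$ with $\xi,\eta\in\C^{**}$. Thus $S^\circ\cong\C^{**}\times \C^{**}$.

For $k\in\{1,\dots,4\}$ let $E_k$ be the scheme $S\cap\{x_k=0\}$. The variable $x_k$ divides exactly one monomial $M_i$ with $i\in\{1,2\}$ and exactly one monomial $M_j$ with $j\in\{3,4\}$. For $k=1,2,3,4$ we have, respectively,
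\begin{equation}\label{eq:pairs}
(i,j)=(1,4),\ (1,3),\ (2,4),\ (2,3).
\end{equation}
Let $N,N'$ be the remaining two monomials. Inside $\{x_k=0\}$, the scheme $E_k$ is given by equations $N=\pm1$ and $N'=\pm 1$.

The product $NN'$ involves all three variables other than $x_k$. So these variables do not vanish on $E_k$, and $E_1,\dots,E_4$ are pairwise disjoint. By \eqref{eq:det}, the exponent vectors of $N$ and $N'$ span a primitive sublattice. Hence $E_k\cong\C^*$ is a translate of a one-dimensional subtorus of $(\C^*)^3$. Since $E_k$ is smooth and is cut out in $\C^4$ by the three equations $x_k=0$, $F=1$, $G=1$, the surface $S$ is smooth along $E_k$. Thus $S$ is smooth, and $S^\circ$ is dense in it.

Put $E=\bigcup_k E_k=S\setminus S^\circ$. Both $H_{\geq 3}(S^\circ)$ and $H_{\geq 2}(E)$ vanish. By \eqref{eq:gysin}, it remains to show that the tube maps
\[
H_0(E)\to H_1(S^\circ)\qquad\text{and}\qquad H_1(E)\to H_2(S^\circ)
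\]
are isomorphisms.

We identify $H_1(T)$ with the lattice of cocharacters of $T$, so that $H_2(T)=\bigwedge^2H_1(T)$. Let $(e_k)$ and $(\varepsilon_i)$ be the bases of $H_1(T)$ dual to $(x_k)$ and $(M_i)$. The map $\xi\mapsto(\xi,\xi-1)$ induces an isomorphism $H_1(\C^{**})\cong H_1((\C^*)^2)$. Hence $H_1(S^\circ)=H_1(T)$. By the K\"unneth formula, $H_2(S^\circ)$ embeds in $H_2(T)$ as the subgroup with basis
\begin{equation}\label{eq:basis}
\varepsilon_i\wedge\varepsilon_j,\qquad i\in\{1,2\},\ j\in\{3,4\}.
\end{equation}

Near $E_k$, the function $x_k$ is a local equation of $E_k$, and the other coordinates do not vanish. So the meridian of $E_k$ has class $e_k$, and the first tube map is an isomorphism.

For the same reason, the tube over a generator of $H_1(E_k)$ has class $\pm e_k\wedge\lambda_k$, where $\lambda_k$ is the primitive cocharacter of the subtorus parallel to $E_k$. The cocharacters annihilated by $N$ and $N'$ form a lattice of rank two. Both $(e_k,\lambda_k)$ and $(\varepsilon_i,\varepsilon_j)$ are bases of this lattice, where $(i,j)$ is as in \eqref{eq:pairs}. Therefore $e_k\wedge\lambda_k=\pm\varepsilon_i\wedge\varepsilon_j$. By \eqref{eq:pairs}, the four tubes give the basis \eqref{eq:basis} up to signs, as required.
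\end{proof}

For $s,t\in\C^*$ let
\[
\tau(s,t)=(s^{15}t^{-22},\ s^{-7}t^{11},\ s^{-10}t^{15},\ s^{7}t^{-10})\in T .
\]
The monomials $M_1,\dots,M_4$ take the values $s,s,t,t$ at this point. Hence coordinatewise multiplication by $\tau(s,t)$ multiplies $F$ by $s$ and $G$ by $t$.

\begin{lem}\label{lem:H}
The divisor $H$ is smooth, and $\pi|_H\colon H\to\Gamma$ induces an isomorphism in homology.
\end{lem}

\begin{proof}
The map $((s,t),a)\mapsto \tau(s,t)\cdot a$ is an isomorphism $(\C^*)^2\times S\to\pi^{-1}((\C^*)^2)$ over $(\C^*)^2$. The curve $\Gamma$ is smooth and lies in $(\C^*)^2$, so $H\cong\Gamma\times S$ over $\Gamma$. Now apply Proposition \ref{prop:S}.
\end{proof}

\section{The complement of $H$ is of log general type}\label{sec:kappa}

\begin{prop}\label{prop:kappa}
The variety $W=\C^4\setminus H$ is of log general type. More precisely, the ratios of elements of $\cL_3(W)$ generate the function field of $W$.
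\end{prop}

\begin{proof}
Let $U=\{a\in T\setminus H: F(a)G(a)\neq 0\}$, and put
\[
\xi=M_1/F,\qquad \eta=M_3/G,\qquad s=F,\qquad t=G .
\]
Then
\begin{equation}\label{eq:M}
(M_1,M_2,M_3,M_4)=(s\xi,\ s(\xi-1),\ t\eta,\ t(\eta-1)).
\end{equation}
By \eqref{eq:det}, the functions $\xi,\eta,s,t$ give an isomorphism $U\cong \C^{**}\times\C^{**}\times ((\C^*)^2\setminus\Gamma)$.

For $i\in\{0,1\}$, the form $\xi^i(d\xi)^{\otimes 3}/(\xi(\xi-1))^2$ on $\P^1$ has poles of order at most $3$ at $0,1,\infty$ and no other poles. So it lies in $\cL_3(\C^{**})$.

The closure of $\Gamma$ in $\P^2$ is a smooth cubic meeting the line at infinity transversally. The form $ds\wedge dt/(h-1)$ has a simple pole along this cubic and no other zeros or poles. Hence for $\ell\in\{1,s,t\}$, the form $\ell\cdot(ds\wedge dt)^{\otimes 3}/(h-1)^3$ lies in $\cL_3(\C^2\setminus\Gamma)$.

By \eqref{eq:log} and \eqref{eq:product}, the twelve forms
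\[
\omega_{i,j,\ell}=\frac{\xi^i\eta^j\ell\cdot (ds\wedge d\xi\wedge dt\wedge d\eta)^{\otimes 3}}{\big(\xi(\xi-1)\eta(\eta-1)\big)^2\,(h-1)^3},\qquad i,j\in\{0,1\},\ \ell\in\{1,s,t\},
\]
lie in $\cL_3(U)$. Their ratios include $\xi,\eta,s,t$, which generate the function field. By \eqref{eq:log}, it remains to check that they are regular on $W$.

From \eqref{eq:M} we get
\[
\frac{dM_1}{M_1}\wedge\frac{dM_2}{M_2}=\frac{ds\wedge d\xi}{s\,\xi(\xi-1)},\qquad
\frac{dM_3}{M_3}\wedge\frac{dM_4}{M_4}=\frac{dt\wedge d\eta}{t\,\eta(\eta-1)} .
\]
Put $\Omega=dx_1\wedge\dots\wedge dx_4$. By \eqref{eq:det}, the product of the two left-hand sides is $\Omega/(x_1x_2x_3x_4)$. Thus
\[
ds\wedge d\xi\wedge dt\wedge d\eta=st\,\xi(\xi-1)\eta(\eta-1)\,\frac{\Omega}{x_1x_2x_3x_4}.
\]
Moreover,
\[
s^2t^2\,\xi(\xi-1)\eta(\eta-1)=M_1M_2M_3M_4=x_1^3x_2^3x_3^5x_4^4 .
\]
Substituting these two identities, we obtain
\[
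\omega_{i,j,\ell}=(s\xi^i)\,(t\eta^j)\,\ell\cdot x_3^2x_4\cdot\frac{\Omega^{\otimes 3}}{g^3}.
\]
Here $s\xi^i\in\{F,M_1\}$, $t\eta^j\in\{G,M_3\}$ and $\ell\in\{1,F,G\}$ are polynomials. So $\omega_{i,j,\ell}$ is regular on $W=\{g\neq 0\}$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:five}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:five}]
Define $\rho\colon\C^5\to\C^4$ by
\[
\rho(x,y,z,u,v)=(x,\ 1+zu,\ zv,\ y).
\]
Then $A=F\circ\rho$ and $B=G\circ\rho$, so $X_c=\{h\circ\pi\circ\rho=z+c\}$. On the hyperplane $\{z=0\}$ we have $(A,B)=(x,y)$.

Fix $c\in\C^*$ and choose $r\in\C^*$ with $r^3=1/c$. Define
\[
\sigma_c\colon X_c\to\C^4,\qquad \sigma_c=\tau(r,r)\cdot\rho,\qquad\text{where } \tau(r,r)=(r^{-7},r^4,r^5,r^{-3}).
\]
We claim that $\sigma_c$ is an admissible modification along $H$.

Since $h$ is homogeneous of degree $3$, we have $\sigma_c^*g=r^3(z+c)-1=z/c$. The morphism $\sigma_c$ maps $X_c\cap\{z\neq 0\}$ isomorphically onto $W$. Indeed, given $a\in W$, write $\tau(r,r)^{-1}\cdot a=(a_1,a_2,a_3,a_4)$. Then the inverse is given by
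\[
z=c\,g(a),\qquad x=a_1,\qquad y=a_4,\qquad u=(a_2-1)/z,\qquad v=a_3/z .
\]

The scheme $E=X_c\cap\{z=0\}$ equals $\{h(x,y)=c\}\times\C^2$, so it is a smooth threefold. It follows that $X_c$ is smooth along $E$. Hence $X_c$ is smooth and connected, and $E$ is a smooth divisor on it.

The composition $\pi\circ\sigma_c|_E\colon E\to\Gamma$ sends $(x,y,u,v)$ to $(rx,ry)$, so it is a trivial $\C^2$-bundle. By Lemma \ref{lem:H}, the map $\sigma_c|_E\colon E\to H$ induces an isomorphism in homology. Finally, the center of $\sigma_c$ is the curve $H\cap\{x_2=r^4,\ x_3=0\}$, which has codimension $3$ in $\C^4$. This proves the claim.

By Lemma \ref{lem:modification} and Proposition \ref{prop:kappa}, $X_c$ is contractible and of log general type. The center of $\sigma_c$ determines $r^4$, hence also $c^4=r^{-12}$. So each center occurs for at most four values of $c$, and the last assertion follows from Lemma \ref{lem:moduli}.
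\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use induction on $n$. The case $n=5$ follows from Theorem \ref{thm:five}.

Let $V\subseteq\C^n$, $n\geq 5$, be a smooth contractible hypersurface of log general type, with a reduced equation $f$. Put $\varphi=t(t-1)$. For a point $a\in V$, the expression $f(a+\varphi w)/\varphi$ is a polynomial in $(w,t)\in\C^n\times\C$. Let $V_a\subseteq \C^{n+1}$ be its zero scheme, and define
\[
\sigma_a\colon V_a\to V\times\C,\qquad \sigma_a(w,t)=(a+\varphi w,\ t).
\]
This is an isomorphism over $\{\varphi\neq 0\}$. The scheme $E=V_a\cap\{\varphi=0\}$ is $\ker(d_af)\times\{0,1\}$, a disjoint union of two copies of $\C^{n-1}$. In particular, $V_a$ is smooth and connected.

Since $V$ is contractible, the map $E\to V\times\{0,1\}$ induces an isomorphism in homology. Its image $\{a\}\times\{0,1\}$ has codimension $n\geq 3$ in $V\times \C$. Thus $\sigma_a$ is an admissible modification along $V\times\{0,1\}$.

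The complement $V\times\C^{**}$ of this divisor is of log general type by \eqref{eq:product}. By Lemma \ref{lem:modification}, each $V_a$ is contractible and of log general type. Different points $a$ give different centers, so by Lemma \ref{lem:moduli} the hypersurfaces $V_a$ fall into uncountably many isomorphism classes.
\end{proof}

\section{The Isotriviality Conjecture fails for $n\geq 3$}\label{sec:iso}

In this section we prove Theorem \ref{thm:iso}. Put
\[
u=1+z+z^2x,\qquad v=1+z^2y,
\]
so that $z^2q=u^3-v^7-3z$. Expanding in $z$, we see that $q$ is a polynomial and that $q|_{z=0}=3+3x-7y$. For $c\in\C$ let
\[
Y_c=\{q=c\}\subseteq\C^3,\qquad L_c=Y_c\cap\{z=0\},\qquad \Sigma_c=\{u^3-v^7=3z+cz^2\}\subseteq\C^3 .
\]
The morphism $(u,v,z)\colon Y_c\to\Sigma_c$ is an isomorphism over $\{z\neq 0\}$. It contracts the line $L_c$ to the point $(1,1,0)$.

\begin{lem}\label{lem:zero}
The polynomial $q$ has no critical points, and $Y_0$ is contractible.
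\end{lem}

\begin{proof}
On $\{z=0\}$ we have $\partial q/\partial x=3$. On $\{z\neq 0\}$ we use $u,v,z$ as coordinates, so that $q=(u^3-v^7)/z^2-3/z$. The derivatives in $u$ and $v$ vanish simultaneously only where $u=v=0$, and there $\partial q/\partial z=3/z^2\neq 0$.

The functions $u,v$ identify $Y_0\setminus L_0$ with $\C^2\setminus\Delta$, where $\Delta=\{u^3=v^7\}$ is homeomorphic to $\C$. By Alexander duality, $\C^2\setminus\Delta$ has the homology of a circle. Since $\Delta$ is irreducible, $\pi_1(\C^2\setminus\Delta)$ is normally generated by a meridian at any smooth point of $\Delta$.

The function $z=(u^3-v^7)/3$ is a local equation both of $L_0$ and of $\Delta$ at its smooth point $(1,1)$. So a meridian of $L_0$ is a meridian of $\Delta$. By Section \ref{sec:gysin}, $Y_0$ is simply connected and acyclic, hence contractible.
\end{proof}

\begin{lem}\label{lem:K3}
Let $c,c'\in\C^*$. The surface $Y_c$ is birational to a K3 surface, and every isomorphism $Y_c\to Y_{c'}$ maps $L_c$ onto $L_{c'}$.
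\end{lem}

\begin{proof}
Put $w=2cz+3$. Then $\Sigma_c$ is the smooth surface $w^2=4c(u^3-v^7)+9$. Up to scaling, this is a Weierstrass equation $w^2=u^3+b(v)$, where $b$ has degree $7$ and simple roots. The corresponding elliptic surface has seven fibers of type $\mathrm{II}$, and one of type $\mathrm{II}^*$ at infinity. It is therefore a K3 surface, and its holomorphic $2$-form is $\omega=du\wedge dv/w$, see \cite{SS}.

The form $\omega$ is regular and nowhere zero on $\Sigma_c$. So its pullback to $Y_c$ is regular and vanishes exactly along $L_c$. Up to a scalar, this pullback is the only $2$-form on $Y_c$ which is holomorphic on a smooth projective completion. This describes $L_c$ intrinsically.
\end{proof}

\begin{prop}\label{prop:distinct}
If $Y_c\cong Y_{c'}$, then $c=c'$.
\end{prop}

\begin{proof}
The surface $Y_0$ is rational, so by Lemma \ref{lem:K3} we can assume that $c,c'\neq 0$. Let $\psi\colon Y_c\to Y_{c'}$ be an isomorphism. Put $K=\C(z)$ and $k=3z+cz^2$.

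The morphism $z\colon Y_c\to\C$ is surjective. Its generic fiber is the curve $u^3-v^7=k$ over $K$, which is geometrically integral and has one place at infinity. Hence a unit on $Y_c$ lies in $K$. It has no zeros or poles on $\C$, so it is constant. By Lemma \ref{lem:K3}, the functions $\psi^*z$ and $z$ have the same divisor $L_c$. Therefore $\psi^*z=\nu z$ for some $\nu\in\C^*$.

The only singular fiber of $z\colon Y_c\to\C$ lies over $-3/c$. It follows that $\nu c'=c$, and so $\psi^*(3z+c'z^2)=\nu k$.

The coordinate ring of the generic fiber has a $K$-basis $u^iv^j$, with $0\leq i\leq 2$ and $j\geq 0$. The pole orders $7i+3j$ of these functions at infinity are pairwise distinct, and $\psi^*$ preserves pole orders. Thus
\[
\psi^*u=\lambda u+\beta(v),\qquad \psi^*v=\mu v+\mu_0,
\]
for some $\lambda,\mu\in K^*$, $\mu_0\in K$ and $\beta\in K[v]$. These satisfy
\[
(\lambda u+\beta(v))^3-(\mu v+\mu_0)^7=\nu k .
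\]
We expand this equality in the above basis, using $u^3=v^7+k$. The terms containing $u^2$ give $\beta=0$. The coefficient of $v^6$ then gives $\mu_0=0$, and the constant term gives $\lambda^3=\nu$.

In particular $\lambda\in\C^*$, and $\psi^*u=\lambda u$ on $Y_c$. But $u=1$ on both $L_c$ and $L_{c'}=\psi(L_c)$. Hence $\lambda=1$, so $\nu=1$ and $c=c'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iso}]
The fibers of $q$ on $\C^n$ are the varieties $Y_c\times\C^{n-3}$. By Lemma \ref{lem:zero}, $q$ has no critical points and its zero fiber is contractible. For $c\neq 0$ we have $\kappa(Y_c)\geq 0$ by Lemma \ref{lem:K3}. So by Lemma \ref{lem:classical}\ref{item:cancel} and Proposition \ref{prop:distinct}, distinct fibers are not isomorphic.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CD} A.~D.~R. Choudary and A. Dimca, \emph{Complex hypersurfaces diffeomorphic to affine spaces}, Kodai Math. J. \textbf{17} (1994), 171--178.

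\bibitem{tD} T. tom Dieck, \emph{Hyperbolic modifications and acyclic affine foliations}, preprint, Mathematisches Institut G\"ottingen, Heft 27 (1992).

\bibitem{tDP1} T. tom Dieck and T. Petrie, \emph{Contractible affine surfaces of Kodaira dimension one}, Japan. J. Math. \textbf{16} (1990), 147--169.

\bibitem{tDP2} T. tom Dieck and T. Petrie, \emph{Homology planes and algebraic curves}, Osaka J. Math. \textbf{30} (1993), 855--886.

\bibitem{Ii} S. Iitaka, \emph{Algebraic geometry}, Graduate Texts in Mathematics, vol.~76, Springer, 1982.

\bibitem{IF} S. Iitaka and T. Fujita, \emph{Cancellation theorem for algebraic varieties}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{24} (1977), 123--127.

\bibitem{Ka1} S. Kaliman, \emph{Smooth contractible hypersurfaces in $\C^n$ and exotic algebraic structures on $\C^3$}, Math. Z. \textbf{214} (1993), 499--509.

\bibitem{Ka2} S. Kaliman, \emph{Exotic analytic structures and Eisenman intrinsic measures}, Israel J. Math. \textbf{88} (1994), 411--423.

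\bibitem{KML} S. Kaliman and L. Makar-Limanov, \emph{Affine algebraic manifolds without dominant morphisms from Euclidean spaces}, Rocky Mountain J. Math. \textbf{27} (1997), 601--609.

\bibitem{KZ} S. Kaliman and M. Zaidenberg, \emph{Affine modifications and affine hypersurfaces with a very transitive automorphism group}, Transform. Groups \textbf{4} (1999), 53--95.

\bibitem{KR} M. Koras and P. Russell, \emph{Contractible threefolds and $\C^*$-actions on $\C^3$}, J. Algebraic Geom. \textbf{6} (1997), 671--695.

\bibitem{LZ} V. Lin and M. Zaidenberg, \emph{An irreducible simply connected algebraic curve in $\C^2$ is equivalent to a quasihomogeneous curve}, Soviet Math. Dokl. \textbf{28} (1983), 200--204.

\bibitem{MS} M. Miyanishi and T. Sugie, \emph{$\mathbb{Q}$-homology planes with $\C^{**}$-fibrations}, Osaka J. Math. \textbf{28} (1991), 1--26.

\bibitem{Pe} T. Pe{\l}ka, \emph{Smooth $\mathbb{Q}$-homology planes satisfying the Negativity Conjecture}, arXiv preprint, 2021.

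\bibitem{Ra} C.~P. Ramanujam, \emph{A topological characterisation of the affine plane as an algebraic variety}, Ann. of Math. (2) \textbf{94} (1971), 69--88.

\bibitem{SS} M. Sch\"utt and T. Shioda, \emph{Elliptic surfaces}, Adv. Stud. Pure Math. \textbf{60} (2010), 51--160.

\bibitem{Za1} M. Zaidenberg, contribution to \emph{Open problems on open algebraic varieties (Montreal 1994 problems)}, arXiv:alg-geom/9506006.

\bibitem{Za2} M. Zaidenberg, \emph{On exotic algebraic structures on affine spaces}, arXiv:alg-geom/9506005.

\bibitem{Za3} M. Zaidenberg, \emph{Selected problems}, arXiv:math/0501457.

\end{thebibliography}

\end{document}
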